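\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ai}{Ai}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\tx}{\tilde{x}}
\newcommand{\tP}{\tilde{P}}
\newcommand{\tw}{\tilde{w}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\vth}{\underline{\theta}}
\newcommand{\vn}{\underline{n}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
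\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Counting massive monster potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish the massive ODE/IM correspondence for all states of the quantum sinh-Gordon model, at every coupling and in every volume.

We consider the meromorphic solutions of the modified sinh-Gordon equation on a cylinder that have the asymptotics of the ground state solution. These are the massive analogue of the monster potentials of Bazhanov-Lukyanov-Zamolodchikov. We prove that the spectral determinant maps them bijectively onto the entire solutions of the quantum Wronskian relation with the prescribed asymptotics.

We then classify the latter. They are all real, their zeros in the physical strip are real and simple, and there is exactly one of them for each vector of the Fock basis. As a consequence, for every occupation number of the zero mode there are exactly $p(N)\,p(\bar N)$ massive monster potentials of level $(N,\bar N)$, where $p$ counts integer partitions.
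\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $0<a<1$ and $s>0$, and put
\begin{equation*}
b=1-a\;,\qquad P(x)=s^2\big(e^{2ax}+e^{-2bx}\big)\;.
\end{equation*}
The modified sinh-Gordon equation for a function $h$ of two complex variables $x,\tx$ is
\begin{equation}\label{eq:mshg}
\partial\tilde\partial\log h=h^2-P\tP\,h^{-2}\;,\qquad \partial=\partial_x\;,\quad\tilde\partial=\partial_{\tx}\;,\quad \tP=P(\tx)\;.
\end{equation}
On the \emph{real plane} $\tx=\bar x$ it is an elliptic equation on the cylinder $\C/i\pi\Z$. It is the compatibility condition of the linear problem
\begin{equation}\label{eq:lax}
\partial\Psi=\begin{pmatrix}-\partial h/h&\lambda\\ \lambda P&\partial h/h\end{pmatrix}\Psi\;,\qquad
\tilde\partial\Psi=\frac1\lambda\begin{pmatrix}0&\tP h^{-2}\\ h^2&0\end{pmatrix}\Psi\;,\qquad\lambda=e^\theta\;,
\end{equation}
and the first component $\psi$ of $\Psi$ solves the Schr\"odinger equation
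\begin{equation}\label{eq:schr}
\partial^2\psi=\big(V+\lambda^2P\big)\psi\;,\qquad V=h\,\partial^2(1/h)\;.
\end{equation}

Lukyanov and Zamolodchikov \cite{LZ} discovered that the spectral determinant of \eqref{eq:lax}, for the real smooth solution of \eqref{eq:mshg}, is the ground state $Q$-function of the quantum sinh-Gordon model on a circle. This is the massive version of the ODE/IM correspondence \cite{DT}. The coupling constant $\beta$ of the model is given by $a=\beta^2/(1+\beta^2)$, and the product of the particle mass and the circumference is
\begin{equation}\label{eq:r}
r=2\rho\sin\pi a\;,\qquad\rho=\frac{s}{2\sqrt\pi}\,\Gamma\Big(-\frac a2\Big)\Gamma\Big(-\frac b2\Big)>0\;.
\end{equation}
According to \cite{Z2,L,BT,T}, the states of the model are described by the entire solutions of the quantum Wronskian relation
\begin{equation}\label{eq:wr}
Q(\theta)Q(\theta+i\pi)-Q(\theta+i\pi a)Q(\theta+i\pi b)=1
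\end{equation}
that behave as $e^{-\rho\cosh\theta}$ at infinity. Two questions arise. Which solutions of \eqref{eq:mshg} correspond to the excited states? And how many are there?

In the massless case the expected answer is given by the monster potentials of Bazhanov, Lukyanov and Zamolodchikov \cite{BLZ}. Conti and Masoero \cite{CM1} attached a partition to each such potential at large momentum, and reduced their enumeration to a conjecture on a perturbation series. They later classified the solutions of the corresponding Bethe equations at large momentum \cite{CM2}. The free-fermion point is studied in \cite{MR}. The massive case is listed as an open direction at the end of \cite{CM1}.

The closest earlier works on the massive case are the following. Bazhanov and Lukyanov \cite{BL} conjectured that excited states of the Fateev model correspond to solutions of a modified sinh-Gordon equation with monodromy-free punctures. Series that recover the classical solution from its Stokes multiplier near infinity appear in \cite{Z1} and \cite[Section 5]{LZ}, and Fioravanti and Rossi \cite{FR1,FR2} derive Lax operators from $Q$-functions through a Marchenko-type equation. On the quantum side, Teschner \cite{T} derived integral equations for the solutions of \eqref{eq:wr} and solved them in large volume. He left as expectations that these solutions continue uniquely to every volume, and that the solutions with real zeros are complete. Existence and uniqueness for the ground state equation are known \cite{FKS,HR}.

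In this paper we answer both questions for every $a$ and $s$, with no genericity or smallness assumption.

\subsection{Notation}
We use the following conventions.
\begin{itemize}
\item We write $\theta=u+iv$ with $u,v$ real.
\item $\sigma_1,\sigma_3$ are Pauli matrices, $e_\pm=2^{-1/2}(1,\pm1)^T$, and $[\xi,\xi']$ is the determinant of two vectors of $\C^2$. Thus $[e_-,e_+]=1$.
\item For a $\C^2$-valued function $\xi(\theta)$ we put $(\Pi\xi)(\theta)=i\sigma_3\,\xi(\theta-i\pi)$ and $\xi_n=\Pi^{-n}\xi$, $n\in\Z$. A matrix function is \emph{twisted} if $G(\theta+i\pi)=\sigma_3G(\theta)\sigma_3$. It is then a function of $\lambda\in\C^*$.
\item For a scalar function $Q$, and for $d\in\{a,b\}$, we put
\begin{equation*}
Q_{m,n}=Q(\theta+i\pi bm+i\pi an)\;,\qquad T_d(\theta)=\frac{Q(\theta+i\pi d)+Q(\theta-i\pi d)}{Q(\theta)}\;.
\end{equation*}
\item A \emph{Fock label} is a finite, possibly empty, sequence of integers $\vn=(n_1\le\dots\le n_M)$. It labels the state of $M$ bosons on a circle with mode numbers $n_j$. Its positive entries form a partition of some $N\geq0$, and the opposites of its negative entries form a partition of some $\bar N\geq0$. We call $(N,\bar N)$ the level of $\vn$.
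\end{itemize}

\begin{definition}\label{def:monster}
A \emph{massive monster potential} is a meromorphic solution $h$ of \eqref{eq:mshg}, defined near the real plane in $\C^2$, such that
\begin{enumerate}
\item $h(x+i\pi,\tx-i\pi)=h(x,\tx)$;
\item on the real plane, $h$ is holomorphic and non-zero for $|\Re x|$ large, and $h/|P|^{1/2}$ tends, uniformly in $\Im x$, to $1$ as $\Re x\to+\infty$ and to a sign $\epsilon$ as $\Re x\to-\infty$.
\end{enumerate}
Two solutions that agree near the real plane are identified. We denote the set of massive monster potentials by $\mc M$.
\end{definition}

The name is justified by Lemma \ref{lem:monodromy} below. The potential $V$ of \eqref{eq:schr} has double poles at the zeros of $h$, and the monodromy about them is trivial for all $\lambda$.

\begin{definition}\label{def:Q}
$\mc Q$ is the set of entire solutions of \eqref{eq:wr} such that $e^{\rho\cosh\theta}Q(\theta)$ tends, uniformly in $|v|\le\pi/2$, to $1$ as $u\to+\infty$ and to a sign $\epsilon$ as $u\to-\infty$.
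\end{definition}

This is the set of \cite[Definition 1]{T}, with the asymptotic condition stated in a precise form. No reality is assumed in either definition.

\subsection{Main results and organisation of the paper}
After some preliminaries in Section \ref{sec:first}, we prove two results, A) and B).

\medskip
A) In Section \ref{sec:direct} we attach to each $h\in\mc M$ its spectral determinant $Q$. This is the determinant of the two solutions of \eqref{eq:lax} that decay at the two ends of the cylinder. In Section \ref{sec:inverse} we solve the inverse problem, and obtain that
\begin{center}
\emph{the map $h\mapsto Q$ is a bijection from $\mc M$ onto $\mc Q$} (Theorem \ref{thm:bijection}).
\end{center}

\medskip
B) In Sections \ref{sec:real} and \ref{sec:bethe} we classify $\mc Q$. Every $Q\in\mc Q$ is real on the real axis, and its zeros in $|v|\le\pi/2$ are finitely many simple real points $\theta_1<\dots<\theta_M$. For $|v|<\pi/2$,
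\begin{equation}\label{eq:Qrep}
Q(\theta)=\exp\left(-\rho\cosh\theta+\int_\R\frac{\ell(t)\,dt}{2\pi\cosh(\theta-t)}\right)\prod_{j=1}^M\tanh\frac{\theta-\theta_j}2\;.
\end{equation}
Here $\ell$ is the bounded non-negative solution of
\begin{equation}\label{eq:tba}
\ell=\log(1+Y)\;,\qquad Y(u)=e^{-r\cosh u+(\varphi*\ell)(u)}\prod_{j=1}^M\frac{\cosh(u-\theta_j)-\sin\pi a}{\cosh(u-\theta_j)+\sin\pi a}\;,
\end{equation}
with $\varphi(u)=\frac1\pi\frac{\sin\pi a\,\cosh u}{\cosh^2u-\cos^2\pi a}$. For a unique Fock label $\vn$, the zeros solve the Bethe equations
\begin{equation}\label{eq:bethe}
Z(\theta_j)=2\pi\Big(n_j+j-\frac{M+1}2\Big)\;,\qquad j=1,\dots,M\;,
\end{equation}
where, with a principal value if $a=\frac12$,
\begin{equation}\label{eq:Z}
Z(u)=r\sinh u+2\sum_{j=1}^M\arctan\frac{\sinh(u-\theta_j)}{\sin\pi a}+\frac1\pi\int_\R\frac{\sin\pi a\,\sinh(u-t)}{\cosh^2(u-t)-\sin^2\pi a}\,\ell(t)\,dt\;.
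\end{equation}
Up to the labelling of the quantum numbers, these are the equations of \cite{T}. We prove that
\begin{center}
\emph{every Fock label arises from exactly one $Q\in\mc Q$} (Theorem \ref{thm:count}).
\end{center}

\medskip
Together, A) and B) give the following.

\begin{theorem}\label{thm:main}
For every $0<a<1$ and $s>0$, the spectral determinant and equations \eqref{eq:bethe} define a bijection between massive monster potentials and Fock labels. In particular, for all $M_0,N,\bar N\geq0$, exactly $p(N)\,p(\bar N)$ massive monster potentials have a label of level $(N,\bar N)$ with $M_0$ vanishing entries.
\end{theorem}

\begin{remark}
The IM side of the correspondence is, in this paper, the set $\mc Q$. We do not construct the quantum Hamiltonian, and we do not prove that its spectrum is described by $\mc Q$. In the notation of \cite{BLZ,LZ,CM1} we treat the range $\alpha=-1/a<-1$, whose massless limit is the quantum KdV model with central charge $c=1+6/(ab)\geq25$. The sine-Gordon range $\alpha>0$ is not treated.
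\end{remark}

\section{First Considerations}\label{sec:first}
We collect here elementary facts on the singularities of $h$, on the primitives of $\sqrt P$, and on the relation \eqref{eq:wr}.

\subsection{Trivial monodromy}
\begin{lemma}\label{lem:monodromy}
Let $h$ be a meromorphic solution of \eqref{eq:mshg} on a simply connected domain $\mc U\subset\C^2$, and let $D$ be the union of its zero and polar divisors. No component of $D$ lies in a line $x=\mathrm{const}$ or $\tx=\mathrm{const}$. For every $\lambda$, all solutions of \eqref{eq:lax} are single-valued on $\mc U\setminus D$.
\end{lemma}
\begin{proof}
At a generic point of a component lying in such a line, the left-hand side of \eqref{eq:mshg} would be holomorphic. The right-hand side would have a pole, because the zeros of $P$ are simple. Hence, near a generic point of any component, $P\tP\neq0$ and
$$h=c\,(x-x_0)^k\big(1+c_1(x-x_0)+\cdots\big)\;,$$
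where $x_0,c,c_1$ are functions of $\tx$ and $x_0'\ne0$. The left-hand side of \eqref{eq:mshg} is $kx_0'(x-x_0)^{-2}+O(1)$, so $k=\pm1$.

If $k=-1$, the absence of a simple pole forces $c_1=0$. Then $V$ is holomorphic at $x_0$, and $\Psi$ is meromorphic in $x$. The case $k=1$ is reduced to this one by the local symmetry $h\mapsto\sqrt{P\tP}/h$, $\Psi\mapsto P^{-\sigma_3/2}\sigma_1\Psi$ of \eqref{eq:mshg} and \eqref{eq:lax}. Small loops about generic points of $D$, and their conjugates, generate the fundamental group of $\mc U\setminus D$.
\end{proof}

\subsection{Flat coordinates}
We continue $P^{1/4}$, positive on $\R$, to the plane cut along the two half-lines $\Re x=0$, $|\Im x|\geq\pi/2$. Let $w_\pm$ be the primitives of $\pm\sqrt P$ on this domain that are given, for $\pm\Re x>0$ respectively, by
\begin{equation*}
w_+=s\sum_{n\ge0}\binom{1/2}{n}\frac{e^{(a-2n)x}}{a-2n}\;,\qquad w_-=s\sum_{n\geq0}\binom{1/2}{n}\frac{e^{-(b-2n)x}}{b-2n}\;.
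\end{equation*}
On these half-planes, the shift $x\to x+i\pi$ multiplies $w_+$ by $e^{i\pi a}$ and $w_-$ by $e^{-i\pi b}$. The analytic continuation of Euler's beta integral gives $w_++w_-=\rho/2$. We put $\tw_\pm=w_\pm(\tx)$ and
\begin{equation*}
\Phi_\pm=\lambda w_\pm+\tw_\pm/\lambda\;,\qquad\text{so that}\qquad\Phi_++\Phi_-=\rho\cosh\theta\;.
\end{equation*}

At the turning point $x_*=i\pi/2$ the series give $w_+\in e^{i\pi a/2}\R$ and $w_-\in e^{-i\pi b/2}\R$. Therefore
\begin{equation}\label{eq:wstar}
w_\pm(x_*)=\frac\rho4\big(1\pm e^{i\pi a}\big)\;,\qquad\Im w_+(x_*)=\frac r8\;.
\end{equation}
Put $W=w_+-w_+(x_*)$. In the strip $0\le\Im x\le\pi/2$ we have $-\pi b/2\le\arg\sqrt P\le\pi a/2$. Integrating $\sqrt P$ along segments issuing from $x_*$, and along vertical segments issuing from $\R$, we find that in this strip $W$ vanishes only at $x_*$ and
\begin{equation}\label{eq:W}
-\pi-\frac{\pi b}2\le\arg W\le\frac{\pi a}2\;,\qquad\Im W\geq-\frac r8\;.
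\end{equation}
The two extreme arguments are taken on the two halves of the line $\Im x=\pi/2$.

Let $\zeta=(\frac32W)^{2/3}$. Then $e^{-i\pi a/3}\zeta$ is real on that line. By reflection, $\zeta$ is holomorphic near the strip $0\le\Im x\le\pi$, where $\zeta\zeta'^2=P$ and $\zeta'\neq0$. On this strip $\arg W=\frac32\arg\zeta$ is defined modulo $3\pi$, and the reflection acts as $\arg W\mapsto\pi a-\arg W$.

\subsection{Consequences of the quantum Wronskian relation}
\begin{lemma}\label{lem:Q}
Let $Q\in\mc Q$ and $d\in\{a,b\}$.
\begin{itemize}
\item[(i)] $Q(\theta)$ and $Q(\theta+i\pi d)$ have no common zero. The function $T_d$ is entire and has period $i\pi(1-d)$.
\item[(ii)] There are constants $c_\pm$ such that, for each $\delta>0$ and uniformly in $|v|\le\pi-\delta$,
\begin{equation*}
e^{\rho\cosh\theta}Q(\theta)=\begin{cases}1+c_+e^{-\theta}+O(e^{-2u})\;,&u\to+\infty\;,\\ \epsilon\big(1+c_-e^{\theta}+O(e^{2u})\big)\;,&u\to-\infty\;.\end{cases}
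\end{equation*}
\item[(iii)] $T_d=O(e^{C\cosh u})$ in the plane, and $Q$ obeys such a bound in each horizontal strip.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The first statement is immediate from \eqref{eq:wr}. Subtracting from \eqref{eq:wr} its shift by $-i\pi d$ gives the periodicity of $T_d$. A pole $\theta_0$ of $T_d$ would then make both $\theta_0$ and $\theta_0+i\pi(1-d)$ zeros of $Q$.

(ii) We treat $u\to+\infty$; the other end is symmetric. For $f=e^{\rho\cosh\theta}Q$, relation \eqref{eq:wr} reads
\begin{equation}\label{eq:f}
f(\theta)f(\theta+i\pi)=1+e^{-r\cosh(\theta+i\pi/2)}f(\theta+i\pi a)f(\theta+i\pi b)\;.
\end{equation}
The exponential is $O(e^{-c\cosh u})$, with $c>0$, when $-\pi+\delta\le v\le-\delta$. So \eqref{eq:f} propagates the limit $f\to1$ from $|v|\le\pi/2$ to $|v|\le\pi-\delta$, in steps of $\pi\min(a,b)$.

Let $|v_0|\le\pi/2-\delta$ and let $u_0$ be large. Apply Cauchy's formula with kernel $1/\sinh(t-\theta)$ to $\log f$ on the half-strip $\Re t\geq u_0$, $|\Im t-v_0|\le\pi/2$. The two horizontal sides together contribute
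$$\int_{u_0+iv_0}^{\infty+iv_0}\frac{\log f(t+i\pi/2)+\log f(t-i\pi/2)}{2\pi\cosh(t-\theta)}\,dt\;,$$
and the numerator is $O(e^{-c\cosh\Re t})$ by \eqref{eq:f}. The vertical side is compact. Expanding the kernels gives $\log f=c_+e^{-\theta}+O(e^{-3u})$ for $|v-v_0|\le\pi/2-\delta$. We conclude by letting $v_0$ vary.

(iii) By (ii), $T_d$ obeys the bound in the period strip $|v|\le\pi(1-d)/2$. The bound for $Q$ then follows from $Q(\theta+i\pi d)+Q(\theta-i\pi d)=T_d(\theta)Q(\theta)$.
\end{proof}

The proof of (ii) uses only \eqref{eq:wr} for large $|u|$ and the limits of Definition \ref{def:Q}. It is uniform in any parameters for which those limits are uniform.

\section{The spectral determinant}\label{sec:direct}
In this Section we fix $h\in\mc M$ and construct its spectral determinant, adapting to singular $h$ the treatment of the ground state in \cite{LZ}. We then show that the determinant belongs to $\mc Q$ and determines $h$. We take $h$ to be defined on a simply connected periodic neighbourhood of the real plane, so that Lemma \ref{lem:monodromy} applies.

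\subsection{Subdominant solutions}
Put $e^{2\eta}=h^2/\sqrt{P\tP}$, with $\eta\to0$ at the two ends.

\begin{lemma}\label{lem:decay}
On the real plane, as $\Re x\to\pm\infty$, $\eta$ and its derivatives with respect to $w_\pm,\bar w_\pm$ are $O(e^{-|w_\pm|})$.
\end{lemma}
\begin{proof}
In the coordinate $w=w_\pm$ the end contains the universal cover of $\{|w|>C\}$, and \eqref{eq:mshg} becomes $\Delta\eta=8\sinh2\eta$. Where $\eta$ is small this implies $\Delta|\eta|^2\geq16|\eta|^2$. Compare $|\eta|^2$ with a multiple of the Bessel function $I_0(4|w-w_0|)$ on the disc of centre $w_0$ and radius $|w_0|-C$. The maximum principle gives $\eta(w_0)=O(e^{-3|w_0|/2})$. Interior elliptic estimates bound the derivatives.
\end{proof}

\begin{lemma}\label{lem:jost}
There are unique solutions $R,L$ of \eqref{eq:lax}, entire in $\theta$, such that for every real $\phi$ with $|v+\phi|\le\pi/2$
\begin{align*}
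e^{\Phi_+}P^{\sigma_3/4}R&\to e_-\quad\text{as }\Re x\to+\infty\text{ with }\arg w_+=\phi\;,\\
e^{\Phi_-}P^{\sigma_3/4}L&\to e_+\quad\text{as }\Re x\to-\infty\text{ with }\arg w_-=\phi\;,
\end{align*}
on the real plane.
\end{lemma}
\begin{proof}
We treat $R$, and write $w=w_+$, $\Phi=\Phi_+$. If $e^{\Phi}P^{\sigma_3/4}R=y_1e_-+y_2e_+$, the system \eqref{eq:lax} becomes
$$dy_1=(\mc Ey)_1\;,\qquad dy_2=2y_2\,d\Phi+(\mc Ey)_2\;,$$
where
\begin{equation*}
\mc E=-\eta_w\,\sigma_1\,dw+\frac1\lambda\begin{pmatrix}1-\cosh2\eta&-\sinh2\eta\\ \sinh2\eta&\cosh2\eta-1\end{pmatrix}d\tw\;.
\end{equation*}
On the ray $\arg w=\phi$ we have $\Phi=2|w|\cosh(\theta+i\phi)$, whose real part is non-decreasing. The condition $y\to(1,0)$ is thus equivalent to the Volterra equations
\begin{equation}\label{eq:volterra}
y_1(x)=1-\int_x^\infty(\mc Ey)_1\;,\qquad y_2(x)=-\int_x^\infty e^{-2(\Phi(x')-\Phi(x))}(\mc Ey)_2(x')\;.
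\end{equation}
By Lemma \ref{lem:decay} they have a unique bounded solution. It is holomorphic in $|v+\phi|<\pi/2$, continuous up to the boundary, and satisfies $y=(1,0)+O(e^{-|w|})$.

Transport this solution along the arcs $|w|=\mathrm{const}$ to another ray $\phi'$. By Gronwall's inequality the error is at most $C|w|\exp\big((4|\phi-\phi'|\cosh u-1)|w|\big)$, which tends to zero if $\phi'$ is close to $\phi$. So the solution is the same for all admissible $\phi$, and it is entire in $\theta$. It extends to the complement of $D$ by Lemma \ref{lem:monodromy}.
\end{proof}

\begin{definition}
The spectral determinant of $h$ is the entire function $Q(\theta)=[R,L]$.
\end{definition}

Besides $\Pi$, the linear problem has the symmetry
$$(\Omega\Psi)(x,\tx,\theta)=e^{i\pi a\sigma_3/2}\,\Psi(x+i\pi,\tx-i\pi,\theta-i\pi a)\;.$$
The operators $\Pi$ and $\Omega$ commute, and they shift the argument of the determinant of two solutions by $-i\pi$ and $-i\pi a$ respectively. By uniqueness, $\Omega R=R$ and $\Omega L=\Pi L$. This gives the first of the identities
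\begin{equation}\label{eq:brackets}
[R_m,L_n]=Q_{m,n}\;,\qquad[R_m,R_{m+1}]=-i\;,\qquad[L_n,L_{n+1}]=i\;.
\end{equation}
The other two are computed at infinity, on a ray with $v+\phi=-\pi/2$. From \eqref{eq:brackets} we get
\begin{equation}\label{eq:three}
R_{-1}+R_1=T_b\,R_0\;,\qquad L_{-1}+L_1=T_a\,L_0\;,\qquad L_0=i\,(Q_{0,0}R_1-Q_{1,0}R_0)\;.
\end{equation}

\subsection{Asymptotics and uniqueness}
The set $D\cap\{x\in\R\}$ has real dimension at most one, by Lemma \ref{lem:monodromy}. So we can choose a smooth path $\Gamma:\R\ni x\mapsto(x,\tx(x))$ that avoids $D$, with $\tx(x)$ close to $x$, and equal to $x$ for large $|x|$.

\begin{proposition}\label{pro:direct}
The spectral determinant belongs to $\mc Q$, with the same sign $\epsilon$ as $h$, and
\begin{equation}\label{eq:trace}
c_+=\int_\Gamma\tfrac12\eta_w^2\,dw+(\cosh2\eta-1)\,d\tw\;,\qquad w=w_+\;.
\end{equation}
The map $h\mapsto Q$ is injective.
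\end{proposition}
\begin{proof}
Relation \eqref{eq:wr} is the Pl\"ucker identity
$$[R_0,L_0][R_1,L_1]-[R_0,L_1][R_1,L_0]=[R_0,R_1][L_0,L_1]\;.$$

Let $u\to+\infty$ with $|v|\le\pi/2$. Equations \eqref{eq:volterra} hold along the whole of $\Gamma$, because $\Re\Phi$ is non-decreasing there up to a bounded error and $\mc E$ is integrable. Hence $y$ is uniformly bounded. Integrating by parts the term with $\eta_w$ in the second equation gives $y_2=O(1/\lambda)$, and then $y_1=1+O(1/\lambda)$, uniformly on $\Gamma$. The same argument applies to $L$. Thus, on $\Gamma$,
\begin{equation}\label{eq:wkb}
(R,L)=P^{-\sigma_3/4}\big((e_-,e_+)+O(1/\lambda)\big)\diag\big(e^{-\Phi_+},e^{-\Phi_-}\big)\;,
\end{equation}
and $e^{\rho\cosh\theta}Q=y_1(-\infty)\to1$. For real $\lambda$ we have moreover $\lambda y_2\to\eta_w/2$ pointwise and boundedly. Inserting this in the first equation of \eqref{eq:volterra} gives \eqref{eq:trace}.

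For $u\to-\infty$ we use a symmetry. The function $h'(x,\tx)=h(\tx,x)$ belongs to $\mc M$, and
\begin{equation}\label{eq:swap}
\Psi\mapsto\begin{pmatrix}0&1/h'\\ h'&0\end{pmatrix}\Psi(\tx,x,-\theta)
\end{equation}
maps solutions of \eqref{eq:lax} for $h$ to solutions for $h'$. It sends $R$ to $-R'$ and $L$ to $\epsilon L'$. Hence $Q(\theta)=\epsilon Q'(-\theta)$, and $Q\in\mc Q$.

Now let $h^{(1)},h^{(2)}$ have the same determinant, and let $x=\tx$ be real and large. By \eqref{eq:three}, a single entire matrix $G(\theta)$ satisfies $GR_n^{(1)}=R_n^{(2)}$ for all $n$. It is twisted, and $GL^{(1)}=L^{(2)}$. By \eqref{eq:wkb}, and by its image under \eqref{eq:swap}, $G$ is bounded in $|v|\le\pi/2$ and tends to $I$ as $u\to+\infty$. So $G=I$ by Liouville's theorem.

The two linear problems therefore coincide along a half-line of the diagonal $x=\tx$. This means that $h^{(1)}$ and $h^{(2)}$ have the same Cauchy data there. The diagonal is not characteristic for \eqref{eq:mshg}, so $h^{(1)}=h^{(2)}$.
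\end{proof}

\section{The inverse problem}\label{sec:inverse}
In this Section we fix $Q\in\mc Q$ and construct $h$. Near the two ends, $h$ is given by convergent series of the kind found in \cite{Z1,LZ}. The difficulty is to join the two ends across the turning point. We do so with a single Riemann-Hilbert problem modelled on Airy functions. Its jumps are cross-ratios of subdominant solutions, as in \cite{GMN}.

\subsection{The two ends}
Let $\mc U_\pm=\{\pm\Re x>X,\ |\tx-\bar x|<\delta\}$. On $\mc U_+$ put $\phi=\arg w_+$ and $K=T_b\,e^{-2\Phi_+}$. By Lemma \ref{lem:Q}(iii), if $\delta$ is small and $X$ is large then $|K|\le e^{-|w_+|\cosh u}$ in the strip $|v+\phi|\le\pi/4$. Hence the equations
\begin{equation}\label{eq:m}
m_j(\theta)=1+\frac{(-1)^j}{2\pi}\int_{\R-i\phi}\frac{K(t)\,m_j(t)}{1+e^{\theta-t}}\,dt\;,\qquad j=1,2\;,
\end{equation}
are solved by Neumann series.

The contour can be moved within that strip. So $m_j$ is holomorphic in $(x,\tx)$, and in $\theta$ for $|v+\phi|<5\pi/4$. Uniformly in $|v+\phi|\le9\pi/8$, it is $1+O(e^{-|w_+|})$, it tends to $1$ as $u\to+\infty$, and it tends to a limit $m_j^0$ as $u\to-\infty$. These limits can be differentiated in $x$ and $\tx$. The residue theorem gives
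\begin{equation}\label{eq:mjump}
m_j(\theta+i\pi)-m_j(\theta-i\pi)=(-1)^{j+1}\,i\,K(\theta)\,m_j(\theta)\;,
\end{equation}
which extends $m_j$ to an entire function of $\theta$. We define
\begin{equation*}
R=\tfrac1{\sqrt2}\,e^{-\Phi_+}P^{-\sigma_3/4}(m_1,-m_2)^T\;,\qquad h_+=(P\tP)^{1/4}m_2^0\;.
\end{equation*}
On $\mc U_-$ we solve \eqref{eq:m} with $\phi=\arg w_-$ and $K=T_a\,e^{-2\Phi_-}$, and we define
\begin{equation*}
L=\tfrac1{\sqrt2}\,e^{-\Phi_-}P^{-\sigma_3/4}(m_1,m_2)^T\;,\qquad h_-=(P\tP)^{1/4}m_2^0\;.
\end{equation*}

\begin{lemma}\label{lem:ends}
The functions $h_\pm$ are periodic solutions of \eqref{eq:mshg}, and $h_\pm/|P|^{1/2}\to1$ at the respective end of the real plane. The vectors $R_n$ solve \eqref{eq:lax} with $h=h_+$, and the vectors $L_n$ solve it with $h=h_-$. They satisfy the first two relations \eqref{eq:three} and the last two relations \eqref{eq:brackets}. Moreover $m_1^0m_2^0=1$.
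\end{lemma}
\begin{proof}
We treat the right end; the left one is identical. Relation \eqref{eq:mjump} says that $R_{-1}+R_1=T_bR_0$. Hence $[R_0,R_1]$ is $i\pi$-periodic. It is bounded in $-\pi\le v+\phi\le0$, with limits $-i$ and $-im_1^0m_2^0$. So it equals $-i$, and $m_1^0m_2^0=1$.

In the same strip, the matrix $\mathbf R=(R_0,R_1)$ satisfies
\begin{equation}\label{eq:Rlimits}
\mathbf R\,e^{\Phi_+\sigma_3}\to\begin{cases}P^{-\sigma_3/4}(e_-,-ie_+)\;,&\lambda\to\infty\;,\\ h_+^{-\sigma_3}\tP^{\sigma_3/4}(e_-,-ie_+)\;,&\lambda\to0\;.\end{cases}
\end{equation}
Since $T_b$ does not depend on $x$ or $\tx$, the matrices $\partial\mathbf R\,\mathbf R^{-1}$ and $\tilde\partial\mathbf R\,\mathbf R^{-1}$ are twisted and holomorphic on $\C^*$. By \eqref{eq:Rlimits}, the first one is $\lambda\left(\begin{smallmatrix}0&1\\P&0\end{smallmatrix}\right)+o(\lambda)$ at $\infty$ and tends to $-(\partial h_+/h_+)\sigma_3$ at $0$. The second one tends to $0$ at $\infty$, and at $0$ it has the polar part prescribed by \eqref{eq:lax}. Liouville's theorem gives \eqref{eq:lax}, and hence \eqref{eq:mshg}.

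Finally, $T_b$ has period $i\pi a$, so \eqref{eq:m} is invariant under $(x,\tx,\theta)\mapsto(x+i\pi,\tx-i\pi,\theta-i\pi a)$. Hence $h_+$ is periodic.
\end{proof}

We now couple the two ends through $Q$. Let $\sR_n(\theta)$ be the value of $R_n$ at a fixed point of $\mc U_+$. Define $\sL=i(Q_{0,0}\sR_1-Q_{1,0}\sR_0)$ and $\sL_n=\Pi^{-n}\sL$.

By the periodicity of $T_b$, the sequences $m\mapsto\sR_m$ and $m\mapsto Q_{m,n}$ obey the same three-term recursion. Hence $[\sR_m,\sL_n]=Q_{m,n}$ for all $m,n$. The Pl\"ucker identity and \eqref{eq:wr} then give $[\sL_n,\sL_{n+1}]=i$. So $\sR_n,\sL_n$ satisfy all of \eqref{eq:brackets} and \eqref{eq:three}. We can therefore define matrices $\Psi_\pm$ on $\mc U_\pm$ by
\begin{equation}\label{eq:Psipm}
\Psi_+\sR_n=R_n\;,\qquad\Psi_-\sL_n=L_n\;,\qquad n\in\Z\;.
\end{equation}
They are twisted and unimodular, holomorphic in $\lambda\in\C^*$, and $O(e^{C\cosh u})$ at each $(x,\tx)$. We have to show that $\Psi_-$ is the meromorphic continuation of $\Psi_+$.

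\subsection{The turning point}
Fix $X'>X$, and let $\mc K$ be the rectangle $|\Re x|\le X'+1$, $0\le\Im x\le\pi$. Near $\mc K$ define
\begin{equation*}
A=\sqrt{2\pi}\,\Big(\lambda^{1/6}\zeta'^{-1/2}\Ai(z)\,,\ \lambda^{-1/6}\zeta'^{1/2}\Ai'(z)\Big)^T\;,\qquad z=\lambda^{2/3}\zeta\;,
\end{equation*}
with $\lambda^c=e^{c\theta}$ and $\zeta^{1/4}\zeta'^{1/2}=P^{1/4}$. The connection formula and the asymptotics of the Airy function give
\begin{equation}\label{eq:airy}
A_{n-1}+A_{n+1}=A_n\;,\qquad[A_n,A_{n+1}]=-i\;,\qquad A=e^{-\lambda W}P^{-\sigma_3/4}\big(e_-+o(1)\big)\;.
\end{equation}
The last formula holds as $\lambda\to\infty$ with $x\neq x_*$ and $|v+\arg W|<3\pi/2$.

We say that $A_n$ is recessive when $|v+\pi n+\arg W|<\pi/2$ modulo $3\pi$. For any three consecutive indices, these sectors and their boundaries cover the $z$-plane. Up to a power of $|\lambda|$, and uniformly in $x$, $|A_n|$ is bounded by $e^{-|\Re\lambda W|}$ in its own closed sector and by $e^{|\Re\lambda W|}$ elsewhere.

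For large $u$ let $\sqrt Q$ be the branch asymptotic to $e^{-\frac\rho2\cosh\theta}$. All square roots below are products and quotients of shifts of this branch. We define a matrix $E(x,\theta)$, for large $u$, as follows. In the sector $S_1$, given by $-\frac\pi2<v<\frac\pi2-\pi a$, we put
\begin{equation}\label{eq:E1}
E\sR_0=\sqrt{Q_{0,0}Q_{0,1}}\,A_0\;,\quad E\sL_0=i\sqrt{\frac{Q_{0,0}}{Q_{0,1}}}\,A_1\;,\quad E\sL_1=i\sqrt{\frac{Q_{0,1}}{Q_{0,0}}}\,A_2\;.
\end{equation}
In the sector $S_2$, given by $\frac\pi2-\pi a<v<\frac\pi2$, we put
\begin{equation}\label{eq:E2}
E\sR_0=\sqrt{\frac{Q_{0,0}}{Q_{-1,0}}}\,A_0\;,\quad E\sL_0=i\sqrt{Q_{0,0}Q_{-1,0}}\,A_1\;,\quad E\sR_{-1}=\sqrt{\frac{Q_{-1,0}}{Q_{0,0}}}\,A_{-1}\;.
\end{equation}
In each line the first two equations define a unimodular matrix. The third one follows from them, by \eqref{eq:airy} and the identities
$$iQ_{0,0}\sL_1=\sR_0+iQ_{0,1}\sL_0\;,\qquad Q_{0,0}\sR_{-1}=Q_{-1,0}\sR_0+i\sL_0\;.$$
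We extend $E$ to all values of $v$ by requiring it to be twisted. As a function of $\lambda$ it then has jumps on four rays.

\begin{lemma}\label{lem:F}
There are an open rectangle $U\supset\mc K$, a number $\Lambda>1$, and an invertible matrix $F$ holomorphic on $U\times\{\Lambda<|\lambda|<\infty\}$, such that $FE^{-1}\to I$ as $\lambda\to\infty$.
\end{lemma}
\begin{proof}
Let $J=E_+E_-^{-1}$ be the jump across one of the rays. By the twisting it is enough to consider two of them.

On $v=\frac\pi2-\pi a$, we compare the first two equations of \eqref{eq:E1} and \eqref{eq:E2}. The jump has eigenvectors $A_0,A_1$ and eigenvalues $(Q_{0,1}Q_{-1,0})^{\mp1/2}$.

Just beyond $v=\frac\pi2$, the first and third equations of \eqref{eq:E1} give, after twisting,
$$E\sR_{-1}=\sqrt{Q_{-1,-1}Q_{-1,0}}\,A_{-1}\;,\qquad E\sL_0=i\sqrt{Q_{-1,0}/Q_{-1,-1}}\,A_1\;.$$
So on this ray the jump has eigenvectors $A_{-1},A_1$ and eigenvalues $(Q_{0,0}Q_{-1,-1})^{\pm1/2}$.

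By \eqref{eq:wr},
$$Q_{0,1}Q_{-1,0}=1+Q_{0,0}Q_{-1,1}\;,\qquad Q_{0,0}Q_{-1,-1}=1+Q_{-1,0}Q_{0,-1}\;.$$
On the respective rays, the arguments of $Q$ on the right have imaginary parts $\pm(\frac\pi2-\pi a)$. With our choice of branches, the eigenvalues are therefore $1+O(e^{-r|\lambda|/2})$. The determinant of the two eigenvectors $A_j,A_k$ has modulus one, so
$$J-I=O\big(e^{-r|\lambda|/2}\,|A_j|\,|A_k|\big)\;.$$

The product $|A_j||A_k|$ is polynomially bounded unless the third Airy solution is recessive. On $v=\frac\pi2$ the third solution is $A_0$, which is recessive for $-\pi<\arg W<0$. Such points of $\mc K$ have $\Im x\le\pi/2$. By \eqref{eq:W} they satisfy
$$|\Re\lambda W|=|\lambda|\,|\Im W|\le r|\lambda|/8\;.$$
On $v=\frac\pi2-\pi a$ the third solution is $A_{-1}$, which is recessive for $\pi a<\arg W<\pi+\pi a$. This is the mirror image of the previous region, and the same bound holds. Thus $J-I=O(|\lambda|^Ce^{-r|\lambda|/4})$ on $\mc K$.

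The exponents in these bounds are continuous in $x$ and $v$. Hence $J-I=O(e^{-r|\lambda|/8})$ for $x$ in an open rectangle $U\supset\mc K$ and $\lambda$ in a thin sector about the ray. By Cauchy's estimate the same holds for $\partial_\lambda J$ on the ray.

Multiply $\log J$ by a smooth cut-off that vanishes for $|\lambda|\le\Lambda/2$ and equals $1$ for $|\lambda|\geq\Lambda$. For large $\Lambda$ the modified jumps are uniformly close to $I$. The Riemann-Hilbert problem $S_+J=S_-$, $S(\infty)=I$, for the modified jumps is then solved by a Neumann series \cite[Chapter 8]{FIKN}. Its solution is invertible, holomorphic in $x$, and tends to $I$ uniformly in $\arg\lambda$. We take $F=SE$.
\end{proof}

The construction at $\lambda=0$ is the mirror image of this one. Let $\bar U$ be the complex conjugate of $U$, and put $\tilde A(\tx,\theta)=-\sigma_1\overline{A(\bar{\tx},-\bar\theta)}$ for $\tx\in\bar U$. Then $\tilde A_n(\tx,\theta)=-\sigma_1\overline{A_n(\bar{\tx},-\bar\theta)}$. So the $\tilde A_n$ satisfy the first two identities \eqref{eq:airy}, and the same bounds as the $A_n$, with $\lambda\to0$ in place of $\lambda\to\infty$. The asymptotic formula becomes
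$$\tilde A=e^{-\tilde W/\lambda}\tP^{\sigma_3/4}\big(e_-+o(1)\big)\;,\qquad\tilde W=\tw_+-\overline{w_+(x_*)}\;.$$
We define $\tilde E$, for large negative $u$, by \eqref{eq:E1} and \eqref{eq:E2} with $(A,Q,\sL)$ replaced by $(\tilde A,\epsilon Q,\epsilon\sL)$. After shrinking $U$ and increasing $\Lambda$, the proof of Lemma \ref{lem:F} yields $\tilde F$, holomorphic and invertible on $\bar U\times\{0<|\lambda|<1/\Lambda\}$, with $\tilde F\tilde E^{-1}\to I$ as $\lambda\to0$.

\subsection{Joining the two ends}
For $(x,\tx)\in U\times\bar U$ we consider the following problem.

\medskip
\noindent\textbf{Problem RH.} Find an invertible matrix $\Psi$, holomorphic in $\lambda\in\C^*$, such that $\Psi F^{-1}$ extends holomorphically to $\infty$ with value $I$, and $\Psi\tilde F^{-1}$ extends holomorphically to $0$ with an invertible value.
\medskip

By Liouville's theorem it has at most one solution.

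\begin{lemma}\label{lem:match}
Let $x_\pm=\pm X'+i\pi/2$. Near $(x_\pm,\bar x_\pm)$, the matrix $\Psi_\pm$ solves Problem RH. The values at $\lambda=0$ of $\Psi_+\tilde F^{-1}$ and $\Psi_-\tilde F^{-1}$ are $h_+^{-\sigma_3}$ and $\epsilon\,h_-^{-\sigma_3}$ respectively.
\end{lemma}
\begin{proof}
At $x_+$ we have $\arg w_+=\arg W=\pi a/2$. Let $\lambda\to\infty$ along a ray of $S_2$. By \eqref{eq:wstar}, $\sqrt{Q_{0,0}/Q_{-1,0}}=e^{-\lambda w_+(x_*)}(1+o(1))$. By \eqref{eq:E2} and \eqref{eq:airy}, the matrix $E(\sR_0,\sR_{-1})$ has the form
$$P^{-\sigma_3/4}\big((e_-,ie_+)+o(1)\big)\,e^{-\lambda w_+\sigma_3}\;.$$
So does $(R_0,R_{-1})=\Psi_+(\sR_0,\sR_{-1})$, since $v+\phi$ and $v-\pi+\phi$ lie in $(-\pi,\pi)$. Hence $\Psi_+E^{-1}\to I$ along the ray.

At $x_-$ we have $\arg w_-=-\pi b/2$ and $\arg W=-\pi-\pi b/2$, and $W=w_-(x_*)-w_-$. Let $\lambda\to\infty$ along a ray of $S_1$. Now $\sqrt{Q_{0,0}/Q_{0,1}}=e^{-\lambda w_-(x_*)}(1+o(1))$. The asymptotics in \eqref{eq:airy} applies to $A_1$ and $A_2$, because $v+\pi+\arg W$ and $v+2\pi+\arg W$ lie in $(-\pi,\pi)$. So both $E(\sL_0,\sL_1)$ and $(L_0,L_1)$ have the form
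$$P^{-\sigma_3/4}\big((e_+,-ie_-)+o(1)\big)\,e^{-\lambda w_-\sigma_3}\;,$$
and $\Psi_-E^{-1}\to I$ along the ray. Both computations remain valid near $(x_\pm,\bar x_\pm)$.

In either case $\Psi_\pm F^{-1}$ is holomorphic for $|\lambda|>\Lambda$ and is $O(e^{C|\lambda|})$. It tends to $I$ on two distinct rays of the relevant sector. Since $\Psi_\pm E^{-1}$ is twisted, it also tends to $I$ on the two opposite rays. These four rays bound angles smaller than $\pi$. By the Phragm\'en-Lindel\"of principle, $\Psi_\pm F^{-1}$ is bounded, hence holomorphic at $\infty$ with value $I$.

At $\lambda=0$ the argument is the same, using the second line of \eqref{eq:Rlimits} and its analogue at the left end. The factor $\epsilon$ arises because $\tilde E$ is defined on $\epsilon\sL$.
\end{proof}

We use the following theorem of Malgrange \cite{Mal}; see also \cite[Chapter I, \S5]{Sab}. Let a holomorphic vector bundle on $\mc S\times\mathbb P^1$, with $\mc S$ a connected complex manifold, be trivial on one line $\{s_0\}\times\mathbb P^1$. Then it is trivial on $\{s\}\times\mathbb P^1$ for all $s$ outside a hypersurface, possibly empty. Moreover, the trivialisation that extends a given holomorphic one along $\mc S\times\{\infty\}$ is meromorphic in $s$.

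\begin{theorem}\label{thm:bijection}
The map $h\mapsto Q$ is a bijection from $\mc M$ onto $\mc Q$.
\end{theorem}
\begin{proof}
By Proposition \ref{pro:direct}, only surjectivity remains. The matrices $F$ and $\tilde F$ are the transition functions of a bundle on $U\times\bar U\times\mathbb P^1$, and Problem RH asks for its normalised trivialisation. By Lemma \ref{lem:match} and Malgrange's theorem, the problem has a solution $\Psi$ that is meromorphic on $U\times\bar U$.

Let $h$ be the lower diagonal entry of $\Psi\tilde F^{-1}$ at $\lambda=0$. It is meromorphic on $U\times\bar U$. Near $(x_+,\bar x_+)$ we have $(\Psi,h)=(\Psi_+,h_+)$, and near $(x_-,\bar x_-)$ we have $(\Psi,h)=(\Psi_-,\epsilon h_-)$. By the identity theorem, these equalities hold along the rectangles $U\cap\{\pm\Re x>X\}$ of the real plane. For the same reason \eqref{eq:mshg}, \eqref{eq:lax} and $\det\Psi=1$ hold on $U\times\bar U$.

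Thus $h$ is meromorphic near the part of the real plane formed by the strip $0\le\Im x\le\pi$ and the two ends. The identity $h(x+i\pi,\tx-i\pi)=h(x,\tx)$ holds for large real $x=\tx$, together with a neighbourhood, by Lemma \ref{lem:ends}. Hence it holds near the whole real axis. So $h$ extends periodically to an element of $\mc M$.

For real $\theta$ and real $x\to\pm\infty$, the vectors $R=\Psi\sR_0$ and $L=\Psi\sL_0$ have the limits of Lemma \ref{lem:jost}. They are therefore the subdominant solutions of $h$, and the spectral determinant is $[\sR_0,\sL_0]=Q$.
\end{proof}

\section{On the reality of the $Q$-functions}\label{sec:real}
Here we prove that every element of $\mc Q$ is real and has only real zeros in the physical strip. Both proofs rest on the same comparison. The winding of a function along a horizontal line forces a periodic entire function to have many real zeros, while its growth limits their total number.

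\subsection{A rigidity lemma}
We put $\tau=\pi a/2$. The following Lemma will be used twice.

\begin{lemma}\label{lem:rigid}
Let $B$ be holomorphic near the strip $|v|\le\tau$, and let $g$ be entire with period $i\pi b$, both real on $\R$. Assume that
\begin{enumerate}
\item $\Im B(u+i\tau)=\mu(u)g(u)$ for real $u$, where $\mu\geq0$ vanishes only on a discrete set;
\item in $|v|\le\tau$, the function $B(\theta)e^{2\rho\cos\tau\cosh\theta}$ is $O(e^{-|u|})$, and it equals $ce^{-\theta}+O(e^{-2u})$ as $u\to+\infty$, for some constant $c$;
\item in $0\le v\le\pi b/2$, the function $g(\theta)e^{\rho\cosh(\theta+i\pi a)-\rho\cosh\theta}$ is $O(e^{-|u|})$.
\end{enumerate}
Then $B=0$.
\end{lemma}
\begin{proof}
If $g=0$ then $B(u+i\tau)=B(u-i\tau)$. So $B$ extends to a periodic entire function that tends to zero at both ends, and $B=0$. Suppose then that neither $g$ nor $B$ vanishes identically, and put
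$$H(u)=\int_{-\tau}^{\tau}\log|B(u+iv)|\,dv+\int_{-\pi b/2}^{\pi b/2}\log|g(u+iv)|\,dv\;.$$
By (2), the first integral is at most $-r\cosh u-\pi a|u|+C$. By (3), the reality of $g$ and the identity $\sin(\pi b/2+\pi a)=\sin(\pi b/2)$, the second one is at most $r\cosh u-\pi b|u|+C$. Hence
\begin{equation}\label{eq:Hupper}
H(u)\le C-\pi|u|\;.
\end{equation}

Write $B(u+i\tau)=\varrho(u)e^{i\vartheta(u)}$, with $\varrho$ and $\vartheta$ real-valued and real-analytic; $\varrho$ may change sign. By Green's formula and the Cauchy-Riemann equations, the distribution $H''$ is $2\vartheta'$ plus a sum of point masses. Each zero of $B$ in the open strip, and each zero of $g$ modulo the period, contributes a mass $2\pi$ at its real part. Each zero of $B$ on one of the two boundary lines contributes $\pi$, and such zeros come in conjugate pairs. In particular, $H''-2\vartheta'$ is a positive measure with mass at least $2\pi$ at every real zero of $\varrho g$.

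By (1), $\vartheta$ can cross a multiple of $\pi$ only at a zero of $\varrho g$. Denoting the fractional part by $\{\cdot\}$, we deduce that
$$H'-2\pi\{\vartheta/\pi\}=H'-2\vartheta+2\pi\lfloor\vartheta/\pi\rfloor$$
is non-decreasing outside a discrete set. So $H'(u)-H'(-u)\geq2\pi\{\vartheta(u)/\pi\}-2\pi$ for almost all $u>0$. Integrating,
\begin{equation}\label{eq:Hlower}
H(u)+H(-u)\geq2H(0)-2\pi u+2\pi\int_0^u\{\vartheta(t)/\pi\}\,dt\;.
\end{equation}

If $c=0$, the bound \eqref{eq:Hupper} improves by $-\pi au$ for $u>0$, which contradicts \eqref{eq:Hlower}. If $c\neq0$, then $\vartheta(u)=-\frac r2\sinh u+\mathrm{const}+o(1)$ as $u\to+\infty$. The integral in \eqref{eq:Hlower} is then unbounded, which contradicts \eqref{eq:Hupper}.
\end{proof}

\begin{proposition}\label{pro:real}
Every $Q\in\mc Q$ is real on the real axis.
\end{proposition}
\begin{proof}
The function $\bar Q(\theta)=\overline{Q(\bar\theta)}$ belongs to $\mc Q$, with the same sign $\epsilon$. Put
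$$B=Q(\theta+i\tau)\bar Q(\theta-i\tau)-Q(\theta-i\tau)\bar Q(\theta+i\tau)\;,\qquad g=\frac{T_a-\bar T_a}{2i}\;.$$
Both are real on $\R$, and $B(\theta+i\tau)-B(\theta-i\tau)=2i\,g\,Q\bar Q$. This is hypothesis (1) of Lemma \ref{lem:rigid}, with $\mu=|Q|^2$.

Hypotheses (2) and (3) follow from Lemma \ref{lem:Q}(ii), because the leading terms of $Q$ and $\bar Q$ agree. For (3) we use that $v+\pi a<\pi$ and $\cos(v-\pi a)\geq\cos(v+\pi a)$ when $0\le v\le\pi b/2$.

Hence $B=0$, that is, $Q/\bar Q$ has period $i\pi a$. By Lemma \ref{lem:Q}(i), applied to $\bar Q$, this ratio has no poles. It tends to $1$ at both ends, so $Q=\bar Q$.
\end{proof}

\subsection{The zeros}
\begin{proposition}\label{pro:zeros}
Let $Q\in\mc Q$ and $d\in\{a,b\}$. The zeros of $Q$ in $|v|\le\pi d$ are finitely many, real and simple. A continuous determination of $\arg Q(u+i\pi d)$ takes each odd multiple of $\pi/2$ exactly once, and it takes these values in decreasing order.
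\end{proposition}
\begin{proof}
Finiteness follows from Lemma \ref{lem:Q}(ii). For a large integer $k$, define $u_k$ by $r\sinh u_k=2\pi k$, and put $d'=1-d$.

We first show that $T_d$ has $2k$ zeros, modulo its period, in $|u|<u_k$. On the segment $u=u_k$, $0\le v\le\pi d'/2$, write
$$T_d=\frac{Q(\theta+i\pi d)}{Q(\theta)}\,(1+\kappa)\;,\qquad\kappa=\frac{Q(\theta-i\pi d)}{Q(\theta+i\pi d)}=e^{ir\sinh\theta}(1+o(1))\;.$$
Where $|\kappa|\geq1/2$ we have $v=O(1/k)$, so that $\arg\kappa=2\pi k\cos v+o(1)=2\pi k+o(1)$. Hence $\Re(1+\kappa)>0$ on the segment. Moreover $\kappa$ is close to $1$ at the lower endpoint and to $0$ at the upper one. So $1+\kappa$ contributes $o(1)$ to the variation of $\arg T_d$.

The first factor has argument $\rho\sinh u_k\,\big(\sin v-\sin(v+\pi d)\big)+o(1)$. This increases from $-\pi k$ to $0$ along the segment, up to $o(1)$. The lower half of the period contributes the same amount, by reality, and the line $u=-u_k$ is treated in the same way. The total variation is $4\pi k$, which proves the claim.

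Next, write $Q(u+i\pi d)=\varrho(u)e^{i\vartheta(u)}$ as in the proof of Lemma \ref{lem:rigid}. Let $M$ be the number of real zeros of $Q$. Let $M_d\geq M$ be the number of its zeros in $|v|\le\pi d$, those on the boundary having weight $\frac12$. All zeros are counted with multiplicity. Apply the argument principle to $Q$ on the rectangle $|u|\le u_k$, $|v|\le\pi d$. Each vertical side contributes $-2\pi k+o(1)$, and therefore
$$\vartheta(u_k)-\vartheta(-u_k)=-\pi(2k+M_d)+o(1)\;.$$
Both $\vartheta(\pm u_k)$ are within $o(1)$ of multiples of $\pi$. So $\vartheta$ takes $2k+M_d$ different odd multiples of $\pi/2$ on $(-u_k,u_k)$.

Each point where it does so is a zero of $2\varrho\cos\vartheta=T_dQ$. But $T_dQ$ has at most $2k+M$ zeros on this interval, counted with multiplicity. It follows that $M_d=M$, that all these zeros are simple, and that each value is taken exactly once. We conclude by letting $k\to\infty$.
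\end{proof}

Since $\max(a,b)\geq\frac12$, all zeros of $Q$ in $|v|\le\pi/2$ are real and simple. We denote them by $\theta_1<\dots<\theta_M$. Clearly $\epsilon=(-1)^M$.

\section{Solving the Bethe equations}\label{sec:bethe}
The set $\mc Q$ and the equations \eqref{eq:Qrep}--\eqref{eq:Z} are symmetric under $a\leftrightarrow b$, so in this Section we assume $a\le\frac12$. We put $\gamma=\frac\pi2-\pi a$. Then $\varphi(u)=\frac1\pi\Re\frac1{\cosh(u+i\gamma)}$ is positive and has integral one.

\subsection{The Fock label of a $Q$-function}
The following derivation of the integral equations is that of \cite{T}. Section \ref{sec:real} supplies its hypotheses.

\begin{lemma}\label{lem:label}
Every $Q\in\mc Q$ satisfies \eqref{eq:Qrep}, \eqref{eq:tba} and \eqref{eq:bethe}, for a unique Fock label $\vn$.
\end{lemma}
\begin{proof}
Put $Y(u)=|Q(u+i\gamma)|^2$ and $\ell=\log(1+Y)$. By reality, \eqref{eq:wr} says that $|Q(u\pm i\pi/2)|^2=e^{\ell(u)}$. The function
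$$e^{\rho\cosh\theta}Q(\theta)\Big/\prod_j\tanh\frac{\theta-\theta_j}2$$
has no zeros in $|v|\le\pi/2$, is positive on $\R$, and tends to $1$ at both ends. The real part of its logarithm equals $\ell/2$ on both boundary lines. Poisson's formula for the strip gives \eqref{eq:Qrep}, and evaluating at $v=\gamma$ gives \eqref{eq:tba}. Evaluating at $v=\pi a$ gives
\begin{equation}\label{eq:phase}
Q(u+i\pi a)=i^M\,|Q(u+i\pi a)|\,e^{-iZ(u)/2}\;.
\end{equation}
Since $T_a$ is entire, $\Re Q(\theta_j+i\pi a)=0$. This means that $Z(\theta_j)/2\pi\in\Z+\frac{M+1}2$. By Proposition \ref{pro:zeros}, these numbers are strictly increasing in $j$. So the integers $n_j$ defined by \eqref{eq:bethe} are non-decreasing.
\end{proof}

\subsection{From the Bethe equations to $Q$-functions}
We now let $r>0$ and $\vth=(\theta_1,\dots,\theta_M)\in\R^M$ be arbitrary. The contraction argument in the next proof is the one of \cite{FKS} and \cite[Proposition 2]{T}.

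\begin{lemma}\label{lem:offshell}
\begin{itemize}
\item[(i)] Equation \eqref{eq:tba} has a unique bounded non-negative solution, which depends analytically on $(r,\vth)$. For each $r_0>0$, the functions $Z(\theta_j)-r\sinh\theta_j$ and their gradients in $\vth$ are bounded on $[r_0,\infty)\times\R^M$.
\item[(ii)] Formula \eqref{eq:Qrep} defines a meromorphic solution of \eqref{eq:wr} without poles in $|v|<\pi$. It has the expansions of Lemma \ref{lem:Q}(ii), and these can be differentiated in $\vth$.
\item[(iii)] If $\vth$ solves \eqref{eq:bethe} for a Fock label $\vn$, then $Q\in\mc Q$ and its label is $\vn$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) We have $0\le Y\le e^{-r+\varphi*\ell}$. So every bounded non-negative solution satisfies $0\le\ell\le-\log(1-e^{-r})$. The map $\ell\mapsto\log(1+Y)$ preserves this set of functions. On it, the map is a contraction for the supremum norm, because $Y/(1+Y)\le e^{-r}$. This gives existence and uniqueness, and the implicit function theorem gives analyticity.

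The derivative $\partial\ell/\partial\theta_k$ solves a linear equation with the same contraction constant and a bounded source. Derivatives in $u$ can be put on $\varphi$ and on the explicit factors in \eqref{eq:tba}. Hence $\ell$ and $\partial\ell/\partial\theta_k$ are bounded in $C^2(\R)$, uniformly for $r\geq r_0$ and $\vth\in\R^M$. The kernel in \eqref{eq:Z} is odd, decays exponentially, and has at most a simple pole on $\R$. The stated bounds follow.

(ii) By \eqref{eq:tba}, $\ell$ is holomorphic and $O(e^{-c\cosh u})$ in a thin strip about $\R$. Moving the contour in \eqref{eq:Qrep}, we extend $Q$ to a strip wider than $|v|\le\pi/2$, where it has the limits of Definition \ref{def:Q}. Plemelj's formula and \eqref{eq:tba} give
$$Q(u+i\pi/2)Q(u-i\pi/2)=e^{\ell(u)}=1+Q(u+i\gamma)Q(u-i\gamma)\;,$$
which is \eqref{eq:wr}.

This relation continues $Q$ meromorphically to the plane, in steps of $\pi a$. To reach $|v|<\pi$ we only divide by values of $Q$ in $0<|v|\le\pi/2$, which are non-zero. The proof of Lemma \ref{lem:Q}(ii) now applies. For each $\delta>0$, all estimates in $|v|\le\pi-\delta$ are uniform as $\vth$ varies in a small complex neighbourhood of a real point. By Cauchy's estimate they can be differentiated in $\vth$.

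(iii) The right-hand sides of \eqref{eq:bethe} are distinct, so the $\theta_j$ are distinct. By \eqref{eq:wr}, $T_a$ has period $i\pi b$. In the period strip $|v|\le\pi b/2$ its only possible poles are simple poles at the $\theta_j$. Formula \eqref{eq:phase} holds for arbitrary $\vth$, and with \eqref{eq:bethe} it shows that the residues vanish. So $T_a$ is entire. Then $Q$ is entire too, by the recursion $Q(\theta+i\pi a)+Q(\theta-i\pi a)=T_aQ$. Finally, Proposition \ref{pro:zeros} shows that $\theta_1<\dots<\theta_M$.
\end{proof}

The next statement is the step that allows us to pass from large volume to every volume.

\begin{proposition}\label{pro:jacobian}
At every solution of \eqref{eq:bethe}, for every $r>0$ and every Fock label, the Jacobian of the map $\vth\mapsto\big(Z(\theta_1),\dots,Z(\theta_M)\big)$ is invertible.
\end{proposition}
\begin{proof}
Let $\dot{\vth}\in\R^M$ belong to its kernel. We denote by a dot the derivative at $t=0$ along the line $\vth(t)=\vth+t\dot{\vth}$. Put $G(\theta)=Q(\theta+i\pi a)+Q(\theta-i\pi a)$. By \eqref{eq:phase}, $G(\theta_j(t))=O(t^2)$. Near $\theta_j$ we write
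$$T_a=\frac{G(\theta)-G(\theta_j(t))}{Q(\theta)}+\frac{G(\theta_j(t))}{Q(\theta)}\;.$$
The first term is holomorphic in $(\theta,t)$, and the second has zero derivative at $t=0$. So $\dot T_a$ has no poles in the period strip, and it is entire. Put
$$B=i\big(\dot Q(\theta+i\tau)Q(\theta-i\tau)-Q(\theta+i\tau)\dot Q(\theta-i\tau)\big)\;,\qquad g=\tfrac12\dot T_a\;.$$
These functions are real on $\R$. Differentiating $G=T_aQ$ gives $B(\theta+i\tau)-B(\theta-i\tau)=2i\,g\,Q^2$. This is hypothesis (1) of Lemma \ref{lem:rigid}, with $\mu=Q^2$. Hypotheses (2) and (3) follow from Lemma \ref{lem:offshell}(ii), because the leading term of $Q$ does not depend on $\vth$.

Hence $B=0$, and $\dot Q/Q$ has period $i\pi a$. If $\dot\theta_j\neq0$, this function has a pole at $\theta_j$, and so also at $\theta_j+i\pi a$. But $Q$ does not vanish at the latter point. Therefore $\dot{\vth}=0$.
\end{proof}

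\subsection{The count}
\begin{theorem}\label{thm:count}
For every $0<a<1$ and $r>0$, each Fock label is the label of exactly one $Q\in\mc Q$.
\end{theorem}
\begin{proof}
By Lemmas \ref{lem:label} and \ref{lem:offshell}, we have to show that \eqref{eq:bethe} has exactly one solution $\vth\in\R^M$. For $M=0$ there is nothing to prove. Otherwise, write the equations as $r\sinh\theta_j=f_j(r,\vth)$. By Lemma \ref{lem:offshell}(i), the $f_j$ and their gradients in $\vth$ are bounded for $r\geq r_0$.

For large $r$, the map $\vth\mapsto\big(\operatorname{arsinh}(f_j/r)\big)_j$ is thus a contraction of $\R^M$, and there is exactly one solution. The same bounds show that the set of solutions $(r,\vth)$ projects properly onto $r\in(0,\infty)$. By Proposition \ref{pro:jacobian}, the projection is a local homeomorphism. It is therefore a covering, and it has one sheet.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
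Combine Theorems \ref{thm:bijection} and \ref{thm:count}. A Fock label is determined by the number of its vanishing entries, a partition of $N$ and a partition of $\bar N$.
\end{proof}

Comparing \eqref{eq:trace} with the expansion of \eqref{eq:Qrep} as $u\to+\infty$, we obtain the following.

\begin{corollary}
For every massive monster potential,
\begin{equation*}
\sum_{j=1}^Me^{\theta_j}-\frac1{2\pi}\int_\R e^t\,\ell(t)\,dt=-\frac12\int_\Gamma\Big(\tfrac12\eta_w^2\,dw+(\cosh2\eta-1)\,d\tw\Big)\;.
\end{equation*}
\end{corollary}

The left-hand side is the Bethe Ansatz expression for the sum of the energy and the momentum of the state, in units of the mass. The right-hand side is a conserved charge of the classical solution. The symmetry \eqref{eq:swap} gives the analogous formula for the difference of energy and momentum.

\begin{remark}\label{rem:curves}
The singularities of $h$ on the real plane need not be isolated. The potential $\overline{h(\bar x,\bar{\tx})}$ has determinant $\bar Q=Q$, so it equals $h$. The potential $h(\tx,x)$ has determinant $\epsilon Q(-\theta)$, whose label is $(-n_M,\dots,-n_1)$. Therefore $h$ is real on the real plane whenever its label is invariant under this change of sign.

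For one particle at rest, $\vn=(0)$, we have in addition $\epsilon=-1$. So $h$ changes sign, and its zeros and poles separate the two ends of the cylinder. In the present model, solutions with finitely many punctures, of the kind proposed in \cite{BL} for the Fateev model, thus cannot account for all states.
\end{remark}

\section{Concluding Remarks}

The monster potentials of \cite{BLZ} are defined by a system of algebraic equations, and counting them is the first test of the correspondence. In the massive case they are replaced by solutions of a nonlinear partial differential equation. We have seen that one requirement, meromorphy, selects the right solutions, and that for the sinh-Gordon model they can be counted exactly in every volume. The same proof shows that the quantum Wronskian relation has no solutions in $\mc Q$ other than those with real simple zeros in the physical strip, and that each of these continues uniquely in the volume. This confirms the expectations of \cite[Section 3.3]{T}.

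Three problems are left open. The first is the massless limit $s\to0$. One expects a potential of level $(N,\bar N)$ to split in this limit into two monster potentials, with $N$ and $\bar N$ apparent singularities, as suggested by \cite[Section 5]{T}. The second is the sine-Gordon range $\alpha>0$. There one end of the cylinder is replaced by a conical point, which should require a Bessel model in addition to the Airy model of Section \ref{sec:inverse}. Complex Bethe roots are also expected, so the count of Sections \ref{sec:real} and \ref{sec:bethe} does not carry over as it stands. The third is the extension to the modified affine Toda equations, where one can ask whether the meromorphic solutions are counted by the Fock space of several species of particles.

\begin{thebibliography}{99}

\bibitem{BL} V.~V. Bazhanov and S.~L. Lukyanov, \emph{Integrable structure of quantum field theory: classical flat connections versus quantum stationary states}, JHEP \textbf{09} (2014) 147.

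\bibitem{BLZ} V.~V. Bazhanov, S.~L. Lukyanov and A.~B. Zamolodchikov, \emph{Higher-level eigenvalues of $Q$-operators and Schr\"odinger equation}, Adv. Theor. Math. Phys. \textbf{7} (2003) 711.

\bibitem{BT} A.~G. Bytsko and J. Teschner, \emph{Quantization of models with non-compact quantum group symmetry: modular XXZ magnet and lattice sinh-Gordon model}, J. Phys. A \textbf{39} (2006) 12927.

\bibitem{CM1} R. Conti and D. Masoero, \emph{Counting monster potentials}, JHEP \textbf{02} (2021) 059, arXiv:2009.14638.

\bibitem{CM2} R. Conti and D. Masoero, \emph{On solutions of the Bethe Ansatz for the Quantum KdV model}, Commun. Math. Phys. \textbf{402} (2023), arXiv:2112.14625.

\bibitem{DT} P. Dorey and R. Tateo, \emph{Anharmonic oscillators, the thermodynamic Bethe ansatz and nonlinear integral equations}, J. Phys. A \textbf{32} (1999) L419.

\bibitem{FR1} D. Fioravanti and M. Rossi, \emph{On the origin of the correspondence between classical and quantum integrable theories}, Phys. Lett. B \textbf{838} (2023) 137706.

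\bibitem{FR2} D. Fioravanti and M. Rossi, \emph{From classical Lax ODEs to quantum integrable theories: the moduli}, arXiv:2605.18695.

\bibitem{FIKN} A.~S. Fokas, A.~R. Its, A.~A. Kapaev and V.~Yu. Novokshenov, \emph{Painlev\'e transcendents. The Riemann-Hilbert approach}, Amer. Math. Soc., 2006.

\bibitem{FKS} A. Fring, C. Korff and B.~J. Schulz, \emph{The ultraviolet behaviour of integrable QFTs, affine Toda field theory}, Nucl. Phys. B \textbf{549} (1999) 579.

\bibitem{GMN} D. Gaiotto, G.~W. Moore and A. Neitzke, \emph{Wall-crossing, Hitchin systems, and the WKB approximation}, Adv. Math. \textbf{234} (2013) 239.

\bibitem{HR} L. Hilfiker and I. Runkel, \emph{Existence and uniqueness of solutions to Y-systems and TBA equations}, arXiv:1708.00001.

\bibitem{L} S.~L. Lukyanov, \emph{Finite temperature expectation values of local fields in the sinh-Gordon model}, Nucl. Phys. B \textbf{612} (2001) 391.

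\bibitem{LZ} S.~L. Lukyanov and A.~B. Zamolodchikov, \emph{Quantum sine(h)-Gordon model and classical integrable equations}, JHEP \textbf{07} (2010) 008.

\bibitem{Mal} B. Malgrange, \emph{Sur les d\'eformations isomonodromiques. I. Singularit\'es r\'eguli\`eres}, in Math\'ematique et physique, Progr. Math. \textbf{37}, Birkh\"auser, 1983.

\bibitem{MR} D. Masoero and G. Ruzza, \emph{ODE/IM correspondence at the free-fermion point. Laguerre Wronskians, shifted symmetric functions, and quantum KdV}, arXiv:2605.24563.

\bibitem{Sab} C. Sabbah, \emph{Isomonodromic deformations and Frobenius manifolds}, Universitext, Springer, 2007.

\bibitem{T} J. Teschner, \emph{On the spectrum of the Sinh-Gordon model in finite volume}, Nucl. Phys. B \textbf{799} (2008) 403, arXiv:hep-th/0702214.

\bibitem{Z1} Al.~B. Zamolodchikov, \emph{Painlev\'e III and 2D polymers}, Nucl. Phys. B \textbf{432} (1994) 427.

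\bibitem{Z2} Al.~B. Zamolodchikov, \emph{On the thermodynamic Bethe ansatz equation in the sinh-Gordon model}, J. Phys. A \textbf{39} (2006) 12863.

\end{thebibliography}

\end{document}
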